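\documentclass[11pt,oneside]{amsart}
\usepackage[margin=1.2in]{geometry}
\usepackage{amsmath,amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\Z}{\mathbb Z}
\newcommand{\pd}{\partial}
\newcommand{\Aa}{\mathcal A}

\begin{document}

\title{Sums of fibered knots and homotopy 4--spheres}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that a homotopy 4--sphere with no 1--handles and two 2--handles is standard if one of the 2--handles is attached along $K\#-K$, where $K$ is any fibered knot. Meier and Zupan proved this for torus knots $K$. More generally, the attaching circle may be any fibered knot in which no prime summand carries more than half of the genus. For hyperbolic $K$, we show that no 1--handles need to be introduced.

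The main tool is a decomposition theorem for Casson--Gordon homotopy 4--spheres that holds for any number of handles. It implies that every Casson--Gordon sphere of a connected sum of iterated torus knots is standard.
\end{abstract}

\maketitle

\section{Introduction}

Gabai's Property R theorem \cite{Ga87} implies that a homotopy 4--sphere with no 1--handles and one 2--handle is diffeomorphic to $S^4$. Exotic 4--spheres have recently been announced \cite{OAI}; we do not use that work, but it adds interest to the next case, that of two 2--handles. Meier and Zupan \cite{MZ} settled this case when one attaching circle is a generalized square knot $T_{p,q}\#-T_{p,q}$. Here $-K$ denotes the reversed mirror image of $K$. We remove the restriction to torus knots.

\begin{theorem}\label{thm:main}
Let $K$ be any fibered knot in $S^3$. Suppose that a homotopy 4--sphere $X$ has a handle decomposition with no 1--handles and two 2--handles, one of which is attached along $K\#-K$. Then $X$ is diffeomorphic to $S^4$.
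\end{theorem}

The attaching link $L$ of such a decomposition is a \emph{2R-link}, meaning a two-component link whose 0--surgery is $\#^2(S^1\times S^2)$. It determines the homotopy sphere, which is denoted $X_L$. A knot has \emph{Weak Property 2R} if every 2R-link containing it can be slid to an unlink after canceling handle pairs are added. By Cerf theory, this is equivalent to $X_L\cong S^4$ for all such links \cite[Section 9]{GST}. The knot has \emph{Stable Property 2R} if canceling 2--handle/3--handle pairs suffice. Theorem~\ref{thm:main} is a special case of the following result.

\begin{theorem}\label{thm:weak}
Let $K$ be a fibered knot each of whose prime summands has genus at most $g(K)/2$. Then $K$ has Weak Property 2R.
\end{theorem}

In the hyperbolic case we obtain a stronger conclusion, which remains open for the square knot.

\begin{theorem}\label{thm:stable}
If $K$ is a hyperbolic fibered knot, then $K\#-K$ has Stable Property 2R.
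\end{theorem}

These statements are not vacuous. If $K$ has tunnel number one, for instance if $K$ is two-bridge, then $K\#-K$ and the double of a tunnel form a 2R-link. As far as we know, the unknot \cite{GST} and the generalized square knots were the only knots known both to lie in a 2R-link and to have Weak Property 2R. Recent work treats particular links containing the square knot \cite{Di} and a homotopy sphere arising from one particular fibered knot \cite{OS}.

Every extension of the closed monodromy of a fibered knot over a handlebody determines a homotopy 4--sphere \cite{CG}, called a \emph{Casson--Gordon sphere}. It is natural to ask whether these are standard (compare \cite[Question 3.5]{LM}). We reduce this question to hyperbolic pieces. A knot is built by cabling and connected sum from unknots and from its \emph{blocks}, which are the maximal companions whose outermost JSJ piece is hyperbolic. A compression $W$ of the monodromy of a fibered knot also determines a homotopy sphere $X(W)$; see Section~\ref{sec:prelim}.

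\begin{theorem}\label{thm:CG}
Let $K$ be a fibered knot with blocks $C_1,\dots,C_m$. Every Casson--Gordon sphere of $K$ is diffeomorphic to $X(W_1)\#\cdots\#X(W_m)$, where $W_i$ is a compression of $C_i$.
\end{theorem}

A fibered knot is \emph{minimal} if it has no nontrivial compression. This holds if its Alexander polynomial has no nonconstant factor of the form $f(t)f(t^{-1})$, or if the knot or its mirror is strongly quasipositive \cite{Ba}.

\begin{corollary}\label{cor:graph}
If all blocks of a fibered knot $K$ are minimal, then every Casson--Gordon sphere of $K$ is standard, and $K$ has Weak Property 2R. This applies to every knot built from unknots by cabling and connected sum.
\end{corollary}

We do not prove Weak Property 2R for all fibered knots, which is the goal suggested in \cite{MZ}. We also do not treat $K\#-K$ for nonfibered $K$. The next observation shows that proving it for all composite knots would settle the whole problem for two 2--handles.

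\begin{proposition}\label{prop:composite}
Every 2R-link is handleslide-equivalent to one with a composite component.
\end{proposition}

Our arguments owe much to earlier work. The passage from 2R-links to handlebody bundles is due to Meier and Zupan, building on \cite{GST}, and so is the idea of twisting along two vertical tori. The study of compressions by characteristic submanifolds goes back to Bonahon \cite{Bo}. Miyazaki \cite{Mi} and Agol and Ren \cite{AR} determine which knots can arise by compressing a connected sum of fibered knots. Our concern is the diffeomorphism type of the resulting 4--manifolds.

\subsection*{Organization}
Section~\ref{sec:prelim} contains background. In Section~\ref{sec:annuli}, we find invariant disks and annuli in handlebodies. Section~\ref{sec:twists} gives two ways to simplify a Casson--Gordon sphere. We prove Theorem~\ref{thm:CG} in Section~\ref{sec:standard}, and Theorems~\ref{thm:main} and~\ref{thm:weak} in Section~\ref{sec:two}. Section~\ref{sec:stable} proves Theorem~\ref{thm:stable} and Proposition~\ref{prop:composite}.

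\section{Preliminaries}\label{sec:prelim}

Manifolds are smooth and oriented. For a knot $K$, we write $E_K$ for its exterior, $Y_K$ for its 0--surgery, $X_0(K)$ for its 0--trace, and $\mu_K$ for its meridian.

\subsection{Fillings}
A \emph{filling} of a fibered knot $K$ is a bundle $Z$ over $S^1$ with connected handlebody fiber $H$, together with an identification $\pd Z=Y_K$. Since $b_1(Y_K)=1$, the fibration of $Y_K$ is unique up to isotopy. Thus $Z=H\times_\Phi S^1$, where $\Phi$ extends the closed monodromy of $K$. The group $\pi_1(Z)$ is normally generated by $\mu_K$ and has abelianization $\Z$.

The associated Casson--Gordon sphere is $X(Z)=X_0(K)\cup Z$. Removing the 0--handle of the trace leaves a homotopy ball $B(Z)$, which is $Z$ with a 2--handle attached along $\mu_K$. If $K$ is trivial, then $Z=S^1\times B^3$ and $X(Z)\cong S^4$ \cite{LP}.

For a diffeomorphism $f$ of $Y_K$, let $Z^f$ be $Z$ with its boundary identification composed with $f$. If $f$ extends over $X_0(K)$, then $X(Z^f)\cong X(Z)$.

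We call a connected submanifold of $\pd Z$ \emph{injective} if its fundamental group injects into $\pi_1(Z)$. For a subbundle of $\pd Z$, this means that its fiber is incompressible in $H$.

\begin{theorem}[{\cite[Theorem 1.5 and Section 3]{MZ}}]\label{thm:MZ}
Let $L=K\cup J$ be a 2R-link with $K$ nontrivial and fibered. There is a filling $Z$ of $K$ such that $L$, after adding a split unlink, is handleslide-equivalent to $K\cup L^+$, where $L^+\subset\pd H$ bounds a cut system for the fiber $H$. One component of $L^+$ is isotopic to $J$ in $Y_K$, and $X_L\cong X(Z)$.
\end{theorem}

The component in question is the curve $c_1^+$ in the proof in \cite{MZ}. It follows that $\pi_1(Z)$ is a quotient of $\pi_1(Y_K)/\langle\!\langle J\rangle\!\rangle$, which is a quotient of $\pi_1(\#^2(S^1\times S^2))$. Hence \emph{this filling has a two-generator fundamental group}.

If $K=K_1\#K_2$, then $Y_K=E_{K_1}\cup(T\times I)\cup E_{K_2}$. The gluing matches meridians and reverses longitudes. The 2--handle of $B(Z)$ is attached along a meridian in the torus $T$, with the framing given by $T$.

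\subsection{Companions and blocks}
We use the following standard facts \cite{Bu,EN}. An incompressible torus in $E_K$ bounds a knot exterior $E_C\subset E_K$, and $C$ is a \emph{companion} of $K$. The companion is \emph{proper} if the torus is not parallel to $\pd E_K$. If $K$ is fibered, the torus can be made transverse to the fibration. Then $C$ is fibered, and a fiber of $K$ meets $E_C$ in $w\geq1$ fibers of $C$. A multicurve invariant under the monodromy sweeps out such tori, so each of its curves separates the fiber.

The \emph{root} of a nontrivial knot $C$ is the JSJ piece of $E_C$ containing $\pd E_C$. There are three possibilities.
\begin{itemize}
\item If $C$ is composite, the root is a composing space: a planar surface times $S^1$, with meridional fibers. Its other boundary tori bound the exteriors of the prime summands.
\item If $C$ is a $(p,q)$--cable, with $p\geq2$, the root is a cable space or a torus knot exterior. We count torus knots as cables of the unknot. The Seifert slope on $\pd E_C$ is $pq$. A cable space has one singular fiber, of order $p$, and has Seifert slope $q/p$ on its inner torus.
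\item Otherwise the root is hyperbolic.
\end{itemize}
The \emph{blocks} of $K$ are its maximal companions with hyperbolic root. The \emph{parts} of $E_K$ are the block exteriors and the Seifert JSJ pieces outside them. A filling is \emph{reduced} if all block exteriors are injective. Equivalently, every companion with hyperbolic root has injective exterior.

A JSJ piece of a fibered 3--manifold has a \emph{degeneracy slope} on each boundary torus. This is the slope of the closed orbits in the suspension of its periodic or pseudo-Anosov monodromy. For a Seifert piece it is the Seifert slope. We need the following result of Gabai \cite[Section 8]{Ga97}; see also \cite[Section 4]{KR}.
\begin{equation}\label{eq:slope}
\text{The root of a fibered knot $C\subset S^3$ has meridional or integral degeneracy slope on $\pd E_C$.}
\end{equation}

\subsection{Compressions}
Let $C$ be a fibered knot. A \emph{compression} of $C$ is an extension of its monodromy over a relative compression body $(F'\times I)\cup(\text{1--handles})$. Here the outer boundary is the fiber of $C$, the inner boundary $F'$ is connected, and the extension is the identity on $\pd F'\times I$. We identify a compression with its mapping torus $W$.

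The surface $F'$ is the fiber of a knot $C'$ in $S^3$, by \cite[Lemma 1.3]{Mi} and geometrization. Filling in $W$ meridionally with $(S^1\times D^2)\times I$ gives a homotopy $S^3\times I$; see \cite[Section 2]{AR}. Capping both ends gives the homotopy sphere $X(W)$. If there are no 1--handles, the compression is \emph{trivial} and $X(W)\cong S^4$. In general,
\begin{equation}\label{eq:quot}
\pi_1(W)/\langle\!\langle\pi_1(F')\rangle\!\rangle=\Pi\rtimes\langle\mu_C\rangle,\qquad \Pi\text{ free of rank }g(C)-g(C').
\end{equation}

\begin{lemma}\label{lem:split}
Let $Z$ be a filling of $K$, and let $C$ be a companion. Then $Z=W\cup_{E_{C'}}Z'$, where $W$ is a compression from $C$ to a knot $C'$, and $Z'$ is a filling of the knot obtained from $K$ by replacing $C$ with $C'$. The fiber of $C'$ is incompressible in the fiber of $Z'$, and
\[X(Z)\cong X(W)\#X(Z').\]
The compression is trivial exactly when $E_C$ is injective. If the longitude of $C$ is null-homotopic in $Z$, then $E_{C'}$ is a solid torus $V$, and $W$ is a filling $Z_C$ of $C$ with $X(W)\cong X(Z_C)$.
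\end{lemma}

\begin{proof}
Compress the $w$ fibers of $C$ in $H$ as far as possible. This produces $w$ disjoint compression bodies with incompressible inner boundaries. They are unique up to isotopy \cite[Section 2]{Bo}, so we may assume that $\Phi$ permutes them. Their inner boundaries are connected, because a handlebody contains no closed incompressible surface. Their complement in $H$ is a handlebody. Taking mapping tori gives $W$ and $Z'$. If the longitude of $C$ is null-homotopic, the inner boundaries are disks.

Now $B(Z)=B(Z')\cup_{E_{C'}}W$, and $E_{C'}$ lies in a 3--ball in $\pd B(Z')=S^3$. Hence
\[B(Z)\cong B(Z')\,\natural\,(B^4\cup_{E_{C'}}W).\]
Attaching $(S^1\times D^2)\times I$ to the second summand adds a collar along a solid torus in its boundary, and the result is punctured $X(W)$. When $C'$ is trivial, the second summand is also $W$ with a 2--handle attached along $\mu_C$, which is $B(Z_C)$.
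\end{proof}

\section{Disks and annuli in handlebody bundles}\label{sec:annuli}

In this section, $Z=H\times_\Phi S^1$ is any handlebody bundle. Seifert fibrations of submanifolds of $\pd Z$ are taken transverse to the surface fibers, so they correspond to subsurfaces with periodic monodromy.

\subsection{Periodic pieces}
The first lemma is a standard form of the Equivariant Loop Theorem. We include the short exchange argument.

\begin{lemma}\label{lem:periodic}
Let $N\subset\pd Z$ be a Seifert fibered subbundle whose surface fiber $M$ is essential in $\pd H$ and has $\chi(M)<0$. If $N$ is not injective, then some vertical incompressible torus in $N$ bounds a properly embedded solid torus in $Z$ whose meridian disks lie in the fibers of $Z$.
\end{lemma}

\begin{proof}
Give $M$ a hyperbolic metric with geodesic boundary that is invariant under the periodic monodromy. Let $\ell$ be the least length of a simple closed geodesic in $M$ that bounds a disk in $H$.

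Suppose that two such geodesics $\alpha,\beta$ of length $\ell$ cross. Arrange that their disks meet only in arcs. The disk of $\beta$ has at least two outermost subdisks, so one of them meets $\beta$ in an arc $\beta'$ of length at most $\ell/2$. The endpoints of $\beta'$ cut off an arc $\alpha'\subset\alpha$ of length at most $\ell/2$. The simple closed curve $\alpha'\cup\beta'$ bounds a disk in $H$. It is essential in $M$, since geodesics form no bigons. It has corners, so its geodesic representative has length less than $\ell$. This is a contradiction.

Thus the orbit of $\alpha$ is a multicurve. If a power of the monodromy exchanges the sides of $\alpha$, replace the multicurve with the boundary of an invariant neighborhood. Its curves bound disjoint disks, unique up to isotopy, which we may assume are permuted by $\Phi$. These disks sweep out the solid torus.
\end{proof}

\begin{corollary}\label{cor:small}
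If $\pd Z$ is Seifert fibered over a sphere with at most three cone points, then $H$ is a ball. Moreover, there are either no cone points or exactly two, of equal order.
\end{corollary}

\begin{proof}
There is no vertical incompressible torus, so Lemma~\ref{lem:periodic} shows that $H$ has genus at most one. A periodic map of a torus that preserves a slope acts on homology by $\pm1$. Its quotient is then a torus or a sphere with four cone points. So $\pd H$ is a sphere, and the monodromy is a rotation.
\end{proof}

\subsection{The characteristic submanifold}

\begin{proposition}\label{prop:JSJ}
Let $\Gamma\subset\pd H$ be a nonempty invariant family of disjoint, essential, pairwise nonparallel curves. Let $R$ be the complement of a neighborhood of $\Gamma$ in $\pd H$. Suppose that $R$ is incompressible in $H$, and that every curve of every invariant multicurve in $R$, including $\pd R$, separates $\pd H$. Then some $\Lambda\in\Gamma$ satisfies one of the following.
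\begin{enumerate}
\item The curve $\Lambda$ is the core of a vertical boundary annulus of a product $S\times I\subset H$ with $\chi(S)<0$ and $S\times\pd I\subset R$. The other vertical annuli are properly embedded and incompressible in $H$. Every power of $\Phi$ that preserves $\Lambda$ preserves $S\times I$.
\item The curve $\Lambda$ is nonperipheral in a connected essential subsurface $M_0\subset\pd H$ that is compressible in $H$, and on which a power of $\Phi$ is isotopic to the identity.
\end{enumerate}
\end{proposition}

\begin{proof}
Let $\Aa$ be the frontier of the characteristic submanifold of $(H,R)$ \cite{JS,Jo}, with redundant parallel copies and annuli parallel into $\pd H$ deleted. It is a family of incompressible annuli with boundary in $R$. It is canonical, so we may assume that $\Phi$ preserves it. Each piece $H_0$ of $H$ cut along $\Aa$ is of one of three types: a solid torus; an $I$--bundle over a surface of negative Euler characteristic, with horizontal boundary $H_0\cap R$; or a simple piece. In the last case, the mapping class group of $(H_0,H_0\cap R)$ is finite \cite[Section 27]{Jo}.

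Let $A\in\Aa$. Both curves of $\pd A$ separate $\pd H$. Since $H^1(H)\to H^1(\pd H)$ is injective, $A$ separates $H$. One side of $A$ meets $\pd H$ in the subsurface between the two curves; call it the \emph{inner} side. The \emph{outer} side meets $\pd H$ in two subsurfaces, each with one boundary curve. In particular, the core of $A$ is null-homologous in the outer side.

The graph dual to $\Aa$ is a finite tree. Direct each edge toward its inner side, and choose a piece $H_0$ that is a sink. The complement of $H_0$ consists of outer sides, so $M_0=H_0\cap\pd H$ is connected.

We claim that $M_0$ is compressible in $H$. This is clear if $H_0=H$. Otherwise, the frontier of $H_0$ is a nonempty union of incompressible annuli in a handlebody, so it has a boundary-compressing disk. The boundary of this disk crosses the core of one annulus $A$ exactly once. The disk cannot lie in the outer side of $A$, where that core is null-homologous, so it lies in $H_0$. Boundary-compressing $A$ gives a disk with boundary in $M_0$. This disk is essential, because $A$ is not parallel into $\pd H$. The claim follows.

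The boundary curves of $M_0$ are nontrivial in $H$. So $M_0$ is not an annulus, and $H_0$ is not a solid torus. Since $R$ is incompressible, $M_0$ contains some $\Lambda\in\Gamma$ as a nonperipheral curve. If $H_0$ is simple, we have (2).

If $H_0$ is an $I$--bundle, then $\Lambda$ is the core of a vertical annulus. Because $\Lambda$ separates $\pd H$, the horizontal boundary is disconnected, and no other vertical annulus lies in $\pd H$. This gives (1).
\end{proof}

When the sides of $\Lambda$ come from knot exteriors, there are few places where it can lie.

\begin{lemma}\label{lem:locate}
Suppose that $\pd Z=N\cup E_{C_1}\cup\dots\cup E_{C_n}$ is a union of subbundles. Assume that the $C_i$ are nontrivial fibered knots, and that all parts of all $E_{C_i}$ are injective.
\begin{enumerate}
\item[(a)] If $n=1$ and $N$ is Seifert fibered over a disk with at most two cone points, then its Seifert slope on $\pd E_{C_1}$ is meridional or integral.
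\item[(b)] If $n\geq3$, the $C_i$ are prime, and $N$ is a planar surface times $S^1$ with meridional fibers, then $N$ is not injective.
\item[(c)] If $Z$ is a filling of $C_1\#C_2$, the $C_i$ are prime, and $N=T\times I$, then the curve $\Lambda=T\cap\pd H$ satisfies (1) or (2) of Proposition~\ref{prop:JSJ}.
\end{enumerate}
\end{lemma}

\begin{proof}
Assume that (a) fails, that (b) fails, or that we are in the setting of (c). In each case $N$ is injective. This needs an argument only in (a). There $\pd N$ is injective, so $N$ is not a solid torus, and all its vertical incompressible tori are boundary-parallel. Its surface fiber is therefore incompressible in $H$: either it consists of annuli, or Lemma~\ref{lem:periodic} applies.

Let $\Gamma$ be the intersection of $\pd H$ with the boundary tori of the parts, with parallel curves identified. Invariant multicurves in the $E_{C_i}$ consist of separating curves. The same holds in $N$, where such curves are peripheral in (a) and lie in a planar surface in (b). So Proposition~\ref{prop:JSJ} provides a curve $\Lambda$.

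Pass to the mapping torus of a power of $\Phi$ that preserves $\Lambda$ and its sides. The two adjacent JSJ pieces have the same degeneracy slope on the torus swept out by $\Lambda$, and if one is Seifert fibered then so is the other. In case (1), this holds because $S\times I$ identifies the monodromies on the two sides. In case (2), it holds because the monodromy is periodic across $\Lambda$.

The curve $\Lambda$ lies on $\pd E_C$, where $C$ is a companion of some $C_i$. Consider the Seifert piece on the other side of this torus.

If it is a composing space, or is $N$ in (b), then $C$ is prime. But the root of $C$ is Seifert fibered with meridional fibers, so $C$ is composite. This is a contradiction.

If it is a cable space, or is $N$ in (a) with surface fiber of negative Euler characteristic, then its slope is neither meridional nor integral. This contradicts \eqref{eq:slope}.

If it is $N$ in (a) with annular fibers, then $N$ is a twisted $I$--bundle over the Klein bottle. In our cover, $N$ lifts to $T^2\times I$, and a deck transformation exchanges its ends. The only slopes preserved by this transformation are the Seifert slope and the longitude of $C$. The common degeneracy slope is preserved and is not the longitude, so it is the Seifert slope. This again contradicts \eqref{eq:slope}.

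The only remaining possibility is that we are in (c) and $\Lambda$ lies on $T$.
\end{proof}

\section{Products and torus twists}\label{sec:twists}

\subsection{Product splittings}
Let $Z$ be a filling of $K_1\#K_2$. A \emph{product splitting} of $Z$ consists of decompositions
\[E_{K_1}=N\cup E_{C_1}\cup\dots\cup E_{C_k},\qquad E_{K_2}=N'\cup E_{C'_1}\cup\dots\cup E_{C'_k},\]
\[Z=(N\times I)\cup Z_1\cup\dots\cup Z_k,\]
with $k\geq0$ and the following properties. The $C_j$ and $C'_j$ are proper companions, except that we allow unknots when $N$ is a cable space. We have $N\times\{0\}=N$, $N\times\{1\}=N'$ and $\pd E_{K_1}\times I=T\times I$. Finally, $Z_j$ is a filling of $C_j\#C_j'$, attached to $N\times I$ along $T_j\times I$, where $T_j=\pd E_{C_j}$.

Filling $N$ along the meridian of $K_1$ gives the complement of the $E_{C_j}$ in $S^3$. By \cite[Proposition 2.1]{Bu}, this is the exterior of a $k$--component unlink, and its compressible boundary slopes are the $\mu_{C_j}$.

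\begin{lemma}\label{lem:product}
If $Z$ has a product splitting, then $X(Z)\cong X(Z_1)\#\cdots\#X(Z_k)$. For $k=0$, this means $X(Z)\cong S^4$.
\end{lemma}

\begin{proof}
Let $N^+$ be $N$ with a 3--dimensional 2--handle attached along the meridian of $K_1$. The 2--handle of $B(Z)$ is this handle times $I$, so $B(Z)=(N^+\times I)\cup Z_1\cup\dots\cup Z_k$.

The manifold $N^+$ is a punctured unlink exterior, and is a ball if $k=0$. For $k>0$ it is a boundary sum, along the sphere boundaries, of punctured solid tori $N_j^+$. Here $N_j^+$ is a collar of $T_j$ with a 2--handle attached along $\mu_{C_j}$. Since $(N_j^+\times I)\cup Z_j=B(Z_j)$, we obtain $B(Z)\cong B(Z_1)\,\natural\cdots\natural\,B(Z_k)$.
\end{proof}

\subsection{Extending twists over the trace}
The \emph{twist} along a torus $\Theta\subset Y_K$ in the direction of a slope $\alpha$ is supported in $\Theta\times[0,1]$. It translates $\Theta\times\{s\}$ by $s\alpha$.

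If $K=K_1\#K_2$, every twist along $T$ extends over $X_0(K)$. Indeed, $T$ is isotopic into $E_K$, so the twist comes from a diffeomorphism of $S^3$ that is the identity near $K$. This extends over $B^4$ by Cerf's theorem \cite{Ce}, and then over the 2--handle.

The next lemma generalizes the key step of \cite[Section 7]{MZ}, with a different proof.

\begin{lemma}\label{lem:twist}
Let $Z$ be a filling of $K$ with $X(Z)\cong S^4$, and let $V\subset Z$ be a properly embedded, separating solid torus. Then the twist along $\pd V$ in the direction of the meridian of $V$ extends over $X_0(K)$.
\end{lemma}

\begin{proof}
Push $\mu_K$ into the interior of $Z$, keeping the framing used to form $B(Z)$. Surgery on this circle has the same effect as attaching a 2--handle along $\mu_K$ and then a 0--framed 2--handle along its belt circle, which is $K$. Since $B(Z)\cong B^4$, the result is $X_0(K)$, up to orientation and relative to the boundary.

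The twist extends to a diffeomorphism $\Psi$ of $Z$ supported in $V\times[0,1]=S^1\times D^2\times[0,1]$, namely
\[\Psi(\theta,z,s)=(\theta,e^{2\pi is}z,s).\]
Any loop can be homotoped to meet this region only in $\{z=0\}$, where $\Psi$ is the identity. So $\Psi(\mu_K)$ is homotopic to $\mu_K$, and hence isotopic to it in the 4--manifold $Z$.

Since $V$ separates, $H_1(Z;\Z/2)$ is generated by loops that miss the support of $\Psi$. Therefore $\Psi$ preserves each spin structure on $Z$. A spin structure distinguishes the two framings of a circle, so after an isotopy relative to $\pd Z$, the map $\Psi$ fixes a framed neighborhood of $\mu_K$. It then extends over the surgery.
\end{proof}

\section{Standardizing the Casson--Gordon spheres}\label{sec:standard}

The following proposition is the inductive step for this section and the next.

\begin{proposition}\label{prop:step}
Let $Z$ be a reduced filling of a nontrivial knot $K$. Then one of the following holds.
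\begin{enumerate}
\item[(A)] The longitude of a proper companion $C$ is null-homotopic in $Z$. In the decomposition $Z=Z_C\cup_VZ'$ of Lemma~\ref{lem:split}, both $Z_C$ and $Z'$ are reduced fillings of knots of genus less than $g(K)$.
\item[(B)] We have $K=K_1\#K_2$ with $K_1,K_2$ prime, and $Z^f$ has a product splitting for some diffeomorphism $f$ of $Y_K$. The $Z_j$ are reduced fillings of knots of genus less than $g(K)$. If $X(Z^f)\cong S^4$, then $X(Z)\cong S^4$. The map $f$ acts trivially on homology, is supported in $N\cup(T\times I)\cup N'$, and is the identity unless $K_1$ and $K_2$ are cables.
\end{enumerate}
\end{proposition}

\begin{proof}
We use repeatedly that an injective submanifold remains injective in any piece of $Z$ containing it.

Suppose first that a proper companion $C$ has null-homotopic longitude. Then $E_C$ does not lie in a block. The knot $C$, and the knot $K'$ obtained by replacing $C$ with the unknot, are both built from unknots and blocks of $K$ by cabling and connected sum. So $Z_C$ and $Z'$ are reduced. We have $g(K)=wg(C)+g(K')$ and $g(C)>0$. The case $w=1$, $g(K')=0$ would make $\pd E_C$ boundary-parallel. Thus both genera are less than $g(K)$, and (A) holds.

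From now on, assume that no proper companion has null-homotopic longitude.

\smallskip
\emph{Step 1: $K$ has exactly two prime summands.} By Lemma~\ref{lem:periodic}, all parts of $E_K$ that miss $\pd E_K$ are injective. The knot $K$ is not a block, because its own longitude is null-homotopic. It is not a torus knot, by Corollary~\ref{cor:small}. It is not a cable of a nontrivial knot, by Lemma~\ref{lem:locate}(a), since the filled cable space fibers over a disk with two cone points and has slope $q/p$.

If $K$ had at least three prime summands, Lemmas~\ref{lem:locate}(b) and~\ref{lem:periodic} would give a vertical torus in the filled composing space whose longitude is null-homotopic. This torus can be isotoped off the surgery solid torus, contrary to our assumption.

So $K=K_1\#K_2$ with $K_1,K_2$ prime. By Lemma~\ref{lem:locate}(c), the curve $\Lambda=T\cap\pd H$ satisfies (1) or (2) of Proposition~\ref{prop:JSJ}.

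\smallskip
\emph{Step 2: the product case.} Suppose that (1) holds. The map $\Phi$ preserves both sides of $\Lambda$, so on $S\times I$ it is isotopic to a product map. The mapping torus of $S\times I$ is therefore $N\times I$, where $N\subset E_{K_1}$ and $N'=N\times\{1\}\subset E_{K_2}$. The other boundary tori of $N$ and $N'$ bound the exteriors of proper companions $C_j$ and $C_j'$.

The complementary pieces $Z_j$ of $N\times I$ are handlebody bundles. The product identification $N\to N'$ preserves surface fibers, so it matches the longitudes of $C_j$ and $C'_j$. It also extends over the meridional fillings of $N$ and $N'$. In these fillings the meridians of the companions are the compressible slopes, so they are matched too. Thus $Z_j$ is a filling of $C_j\#C'_j$. It is reduced, and $g(C_j\#C_j')<g(K)$. Hence (B) holds with $f$ the identity.

\smallskip
\emph{Step 3: the periodic case.} Suppose that (2) holds. The roots of $K_1$ and $K_2$ are then Seifert fibered with the same slope on $T$. Since $K_1$ and $K_2$ are prime, they are cables. The two roots and $T\times I$ form a Seifert manifold $Y_0$ whose surface fiber contains $M_0$ up to isotopy. Its base is a sphere with four \emph{marked points}, each a cone point or a boundary circle.

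By Lemma~\ref{lem:periodic}, some vertical incompressible torus $\Theta\subset Y_0$ bounds a solid torus $V\subset Z$. It is not boundary-parallel, because the components of $\pd Y_0$ are injective. So it lies over a curve that divides the marked points into two pairs. Since $\Theta$ separates $Y_K$, the solid torus $V$ cuts $Z$ into two handlebody bundles. On the boundary of each, the Seifert fibration extends over $V$ with at most one new singular fiber.

No pair consists of a cone point and a boundary circle. Otherwise the corresponding bundle would contradict Lemma~\ref{lem:locate}(a). If a pair consists of two cone points, then Corollary~\ref{cor:small} shows that they have equal order and that the corresponding bundle is $S^1\times B^3$.

It follows that either both $K_i$ are cables of nontrivial knots or both are torus knots. The two cone points of a torus knot exterior have coprime orders. So in either case one pair consists of a cone point from each root, and these have the same order $p$. Since the Seifert slopes agree, $K_1$ and $K_2$ are the $(p,q)$-- and $(p,-q)$--cables of knots $C$ and $C'$, possibly trivial. Their cable spaces $N$ and $N'$ are mirror images. Thus $N\cup(T\times I)\cup N'$ is the double of $N$ along $T$, and $\Theta$ separates its two singular fibers from $E_C$ and $E_{C'}$.

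\smallskip
\emph{Step 4: untwisting $\Theta$.} The cabling annulus $a\subset N$ cuts $N$ into a solid torus and a collar of $\pd E_C$. Its double is the vertical torus $\Theta_0=\pd(a\times I)$. Let $\alpha_0\subset\Theta_0$ be the double of a spanning arc of $a$.

Consider the twist along $T$ in the meridional direction and the twist along $\Theta_0$ in the direction $\alpha_0$. Both directions meet a Seifert fiber once. So these twists cover Dehn twists about two curves in the base that intersect twice. Such Dehn twists generate the pure mapping class group of the four-times marked sphere, which acts transitively on the curves inducing a given partition of the marked points. Hence some product $f$ of our two twists takes $\Theta$ to $\Theta_0$, after an isotopy supported in the double of $N$. Both tori separate, so $f$ acts trivially on homology.

In $Z^f$, the solid torus $V$ has boundary $\Theta_0$. Its meridian is the unique slope on $\Theta_0$ on which the generator of $H^1(Y_K)$ vanishes. This slope is $\alpha_0$, since that class is symmetric on the double of $N$. So we may identify $V$ with $a\times I$.

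Now compare $Z^f$ cut along $V$ with $N\times I$ cut along $a\times I$. On the side containing the singular fibers, both pieces are $S^1\times B^3$, and the identification of their boundaries extends \cite{LP}. On the other side, the piece of $N\times I$ is $T^2\times I\times I$. It embeds in the other piece $Z''$ of $Z^f$ as a collar of $\pd Z''\setminus(E_C\cup E_{C'})$. Therefore
\[Z^f=(N\times I)\cup Z_1,\qquad Z_1\cong Z''.\]
The mirror identification of $N$ with $N'$ matches the meridians and reverses the longitudes of $C$ and $C'$. So $Z_1$ is a filling of $C\#C'$, a knot of smaller genus. It is reduced because $f$ is the identity on $E_C\cup E_{C'}$.

Finally, suppose that $X(Z^f)\cong S^4$. By Lemma~\ref{lem:twist}, the twist along $\Theta_0$ extends over $X_0(K)$. So does the twist along $T$. Hence $f$ extends, and $X(Z)\cong X(Z^f)$.
\end{proof}

\begin{theorem}\label{thm:reduced}
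If $Z$ is a reduced filling of a fibered knot $K$, then $X(Z)\cong S^4$.
\end{theorem}

\begin{proof}
We induct on $g(K)$, starting with the unknot. In case (A) of Proposition~\ref{prop:step}, apply Lemma~\ref{lem:split}. In case (B), Lemma~\ref{lem:product} gives $X(Z^f)\cong S^4$, and hence $X(Z)\cong S^4$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:CG} and Corollary~\ref{cor:graph}]
Apply Lemma~\ref{lem:split} to the blocks $C_1,\dots,C_m$ in turn. We obtain
\[X(Z)\cong X(W_1)\#\cdots\#X(W_m)\#X(Z').\]
Here $Z'$ fills a knot built from unknots and $C'_1,\dots,C'_m$ by cabling and connected sum, and each $E_{C_i'}$ is injective in $Z'$. Every companion with hyperbolic root lies in some $E_{C_i'}$. So $Z'$ is reduced, and $X(Z')\cong S^4$. If the blocks are minimal, all the $W_i$ are trivial. Weak Property 2R then follows from Theorem~\ref{thm:MZ}.
\end{proof}

\section{Fillings that come from 2R-links}\label{sec:two}

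The summands of $K\#-K$ may well admit compressions, for example when $K$ is ribbon. We now show that such compressions cannot occur in a filling with two-generator fundamental group.

\subsection{A rank estimate}
For an automorphism $u$ of a tree, let $\mathcal T_u$ be the set of points fixed by some nonzero power of $u$. We use the following theorem of Kapovich and Weidmann \cite{KW}. \emph{Suppose that a torsion-free, nonfree, two-generator group acts on a tree without inversions. Then it has a generating pair $u,s$ such that $\mathcal T_u\cap\mathcal T_s\neq\emptyset$ or $\mathcal T_u\cap s\mathcal T_u\neq\emptyset$.}

\begin{lemma}\label{lem:rank}
For $i=1,2$, let $G_i=\Pi_i\rtimes\langle t\rangle$, where $\Pi_i$ is a nontrivial finitely generated free group and $t$ has infinite order and normally generates $G_i$. Then $G=G_1*_{\langle t\rangle}G_2$ cannot be generated by two elements.
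\end{lemma}

\begin{proof}
We first show that no power $t^k$ with $k>0$ is central in $G_i$. Otherwise $G_i/\langle t^k\rangle=\Pi_i\rtimes\Z/k$ is the fundamental group of a finite graph of finite groups \cite{KPS}. All vertex groups embed in $\Z/k$, and we may take $\langle t\rangle$ to be the group of a vertex $v$. The graph is a tree, because $t$ normally generates.

Since $\Pi_i\neq1$, some edge group $G_e$ is a proper subgroup of the group at the endpoint of $e$ farther from $v$. Map the vertex groups beyond $e$ to $(\Z/k)/G_e$ by projection, and map the other vertex groups trivially. This is a nontrivial homomorphism that kills $t$, a contradiction.

Now let $G$ act on its Bass--Serre tree. The stabilizer of an edge $e$ is generated by a conjugate $t_e$ of $t$. If a nontrivial element $x$ fixes two edges $e$ and $ce$, then $x=t_e^k=t_{ce}^k$, where $k$ is its image in the abelianization. So $c$ commutes with $x$. Thus the centralizer of $x$ acts transitively on the edges of the subtree fixed by $x$. In particular, the centralizer of $t^k$ in $G$ is generated by its centralizers in $G_1$ and $G_2$.

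For a vertex $v$ and $k\neq0$, let $U_k(v)$ be generated by the stabilizer $G_v$ and the centralizer of $t_e^k$, where $e$ is an edge at $v$. This group does not depend on $e$, and $U_k(v)\subset U_{kl}(v)$. It is a proper subgroup of $G$. Indeed, if $G_v=G_1$, then $U_k(v)$ is the amalgam of $G_1$ with the centralizer of $t^k$ in $G_2$, and that centralizer is not all of $G_2$. The other case is symmetric.

If $v\in\mathcal T_u$, then $u\in U_k(v)$ for some $k$. For either $u$ fixes $v$, or a power of $u$ fixes the path from $v$ to a vertex fixed by $u$, and so equals $t_e^k$ for an edge $e$ at $v$.

Suppose that $G$ has two generators. It is torsion-free, and it is not free because it is noncyclic with abelianization $\Z$. Choose $u,s$ as in the theorem above. If a vertex $v$ lies in $\mathcal T_u\cap\mathcal T_s$, then $u$ and $s$ lie in a common $U_k(v)$.

Otherwise, some nonzero power $x$ of $u$ fixes vertices $v$ and $s^{-1}v$. If these coincide, then $s\in G_v$. If not, $x$ fixes the path between them. Some $c$ centralizing $x$ takes the first edge of this path to the last. The action preserves the two types of vertices, so $cv=s^{-1}v$ and $sc\in G_v$. In both cases $u$ and $s$ again lie in a common $U_k(v)$. This contradicts the fact that they generate $G$.
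\end{proof}

\subsection{Free quotients}
A \emph{free quotient} of a filling $Z$ is a surjection $\pi_1(Z)\to\Pi\rtimes\Z$ lifting the abelianization map, where $\Pi$ is a nontrivial finitely generated free group. It \emph{kills} a connected subspace $Q$ if it is trivial on the kernel of $\pi_1(Q)\to H_1(Z)$. For example, the identity map is a free quotient of any filling of a nontrivial knot.

We pass free quotients across the splittings of Proposition~\ref{prop:step} in two ways.

\emph{Collapsing.} If $Z=Z_C\cup_VZ'$, then abelianizing $\pi_1(Z_C)$ gives a surjection $\pi_1(Z)\to\pi_1(Z')$. Composing it with a free quotient of $Z'$ gives a free quotient of $Z$ that kills $Z_C$.

\emph{Extending.} Let $Z_*$ be $Z_C$, or one of the $Z_j$ in a product splitting. Suppose that a free quotient $\pi_1(Z_*)\to\Pi\rtimes\langle m\rangle$ kills the gluing region, where $m$ is the image of the meridian. Let $w$ be the class of that meridian in $H_1(Z)$. Mapping the rest of $Z$ to $H_1(Z)=\langle t\rangle$ gives a surjection
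\[\pi_1(Z)\to(\Pi\rtimes\langle m\rangle)*_{m=t^w}\langle t\rangle.\]
The kernel of the map from this amalgam to $\Z$ is a free product of $w$ copies of $\Pi$. So this is a free quotient of $Z$, and it kills the complement of $Z_*$.

\begin{lemma}\label{lem:free}
Let $Z$ be a reduced filling of $K=K_1\#K_2$, where $g(K_1)>g(K_2)$. Then some free quotient of $Z$ kills $E_{K_2}$.
\end{lemma}

\begin{proof}
We induct on $g(K)$. If $K_2$ is trivial, use the identity map. Otherwise apply Proposition~\ref{prop:step}. Note that $E_{K_2}$ is killed as soon as its pieces, in a decomposition along tori, are killed. This is because its fiber is cut into the fibers of these pieces by separating curves.

In case (A), the torus $\pd E_C$ can be isotoped into the exterior of a prime summand of $K$, or to a vertical torus in the root. There are three possibilities.
\begin{itemize}
\item If $E_C\subset E_{K_1}$, extend the identity quotient of $Z_C$.
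\item If $E_C\subset E_{K_2}$, then $Z'$ fills $K_1\#K_2'$ with $g(K_2')<g(K_2)$. Apply induction to $Z'$ and collapse $Z_C$.
\item Otherwise $K=C\#K'$, and the prime summands of $K$ are divided between $C$ and $K'$. In at least one of these two knots, the summands from $K_1$ have larger total genus than those from $K_2$. Apply induction to that knot, and then extend or collapse. The result kills the exterior of each prime summand of $K_2$.
\end{itemize}

In case (B), the knots $K_1$ and $K_2$ are the two prime summands, and
\[g(K_1)-g(K_2)=\sum_j w_j\bigl(g(C_j)-g(C_j')\bigr),\]
where the $w_j$ are the winding numbers. Choose $j$ with $g(C_j)>g(C_j')$. By induction, some free quotient of $Z_j$ kills $E_{C_j'}$, and hence kills $T_j\times I$. Its extension to $Z^f$ kills $N\times I$ and every $E_{C_i'}$. Since $f$ is supported in $N\cup(T\times I)\cup N'\subset N\times I$, it also kills the original submanifold $E_{K_2}\subset\pd Z$.
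\end{proof}

\begin{proposition}\label{prop:injective}
Let $Z$ be a filling of $K_1\#K_2$, where $g(K_1)\leq g(K_2)$. If $\pi_1(Z)$ is generated by two elements, then $E_{K_1}$ is injective.
\end{proposition}

\begin{proof}
Suppose not. By Lemma~\ref{lem:split}, we have $Z=W\cup_{E_{K_1'}}Z'$, where $Z'$ fills $K_1'\#K_2$ and $g(K_1')<g(K_1)$.

We claim that some free quotient of $Z'$ kills $E_{K_1'}$. If $E_{K_2}$ is injective in $Z'$, then $Z'$ is reduced, and Lemma~\ref{lem:free} applies because $g(K_2)>g(K_1')$. Otherwise Lemma~\ref{lem:split} gives $Z'=W_2\cup Z''$, where $W_2$ is a nontrivial compression of $K_2$ and $E_{K_1'}\subset Z''$. In that case, use the quotient \eqref{eq:quot} on $W_2$ and abelianize $\pi_1(Z'')$. This proves the claim.

Let $\Pi_2\rtimes\langle\mu\rangle$ be this quotient of $\pi_1(Z')$, where $\mu$ is the meridian. Let $\Pi_1\rtimes\langle\mu\rangle$ be the quotient \eqref{eq:quot} of $\pi_1(W)$. In both, the image of $\pi_1(E_{K_1'})$ is $\langle\mu\rangle$, and $\mu$ is a normal generator. By van Kampen's theorem, $\pi_1(Z)$ surjects onto
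\[(\Pi_1\rtimes\langle\mu\rangle)*_{\langle\mu\rangle}(\Pi_2\rtimes\langle\mu\rangle).\]
This contradicts Lemma~\ref{lem:rank}.
\end{proof}

\begin{proof}[Proof of Theorems~\ref{thm:main} and~\ref{thm:weak}]
The unknot has Property 2R \cite{GST}. So let $K$ be a nontrivial knot as in Theorem~\ref{thm:weak}, and let $L$ be a 2R-link containing it. By Theorem~\ref{thm:MZ}, $X_L\cong X(Z)$ for a filling $Z$ of $K$ with two-generator fundamental group.

Each prime summand of $K$ has genus at most that of the sum of the others. Its exterior is therefore injective, by Proposition~\ref{prop:injective}. Every block lies in the exterior of a prime summand, so $Z$ is reduced. Theorem~\ref{thm:reduced} gives $X_L\cong S^4$.

Theorem~\ref{thm:main} follows, since every prime summand of $K\#-K$ has genus at most $g(K)=g(K\#-K)/2$.
\end{proof}

\section{Stable Property 2R and the remaining cases}\label{sec:stable}

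The next proof uses Waldhausen's theorem in the same way as Reid's observation on tunnel number one links, recorded in \cite[Section 3]{GST}.

\begin{proof}[Proof of Theorem~\ref{thm:stable}]
Let $Q=K\#-K$, and let $Q\cup J$ be a 2R-link. Take $Z$ and $L^+$ from Theorem~\ref{thm:MZ}. By Proposition~\ref{prop:injective}, both summand exteriors are injective. These summands are the only proper companions of $Q$, so $Z$ is reduced and case (A) of Proposition~\ref{prop:step} is impossible. Since $K$ is hyperbolic, case (B) holds with $f$ the identity and $k=0$. Thus $Z=E_K\times I$ and $H=F\times I$, where $F$ is the fiber of $K$.

Choose arcs $a_1,\dots,a_{2g}$ that cut $F$ into a disk. Any two cut systems for $H$ are related by slides in $\pd H$, and isotopies in $Y_Q$ are realized by slides over $Q$. So we may take $L^+=\bigcup_i\pd(a_i\times I)$.

Attach a 3--dimensional 2--handle to $E_K$ along a meridian that misses the $a_i$. The result is a ball; let $\kappa$ be the cocore arc of the handle. Then $(S^3,Q\cup L^+)$ is the double of the tangle $\kappa\cup a_1\cup\dots\cup a_{2g}$ in this ball. The exterior of the tangle is $F\times I$ with one 1--handle attached, which is a handlebody. So the tangle, together with a complementary ball, is a spine of a Heegaard splitting of $S^3$.

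By Waldhausen's theorem \cite{Wa}, this splitting is standard. Hence the tangle can be made trivial by isotopies and by sliding its arcs over one another. The double of an arc slide is a handleslide, and the double of a trivial tangle is an unlink. Thus $Q\cup L^+$ is handleslide-equivalent to an unlink.
\end{proof}

The band in the final proof is of the kind studied by Bleiler and Eudave-Mu\~noz \cite{BE}.

\begin{proof}[Proof of Proposition~\ref{prop:composite}]
Choose a ball that meets the link in a trivial two-string tangle, with one string from each component. Its double branched cover is a solid torus. Take a $(3,1)$--curve of winding number three in this solid torus, and perform surgery along the cabling slope. The result is the connected sum of a lens space of order three and a solid torus whose meridian has distance three from the original meridian.

The curve is strongly invertible and the slope is integral. By the Montesinos trick, the surgery covers a band move inside the ball. The new tangle is a rational tangle with a trefoil tied in one string. Since three is odd, it pairs the four endpoints differently from the old tangle. So the band joins the two components of the link.

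The handleslide along this band produces a component with a trefoil summand. Every component of a 2R-link is slice in a homotopy ball \cite{GST}, so this component is not itself a trefoil. Hence it is composite.
\end{proof}

We close by recording what is left among fibered knots. Suppose that a 2R-link $L$ has a fibered component $K$ and that $X_L$ is exotic. By Theorem~\ref{thm:reduced}, some block of $K$ compresses in the associated filling, so that block is not minimal. By Proposition~\ref{prop:injective}, it lies in a prime summand of genus greater than $g(K)/2$. Hyperbolic fibered ribbon knots are the basic examples not covered by our results.

\end{document}
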